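\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sm}{\mathsf m}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Brown}{Brown}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Ginibre statistics for the sum of a Hermitian matrix and a randomly rotated skew-Hermitian matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
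\maketitle

\begin{abstract}
We find the local bulk eigenvalue statistics of
\[X_N+iU_NY_NU_N^*,\]
where $X_N$ and $Y_N$ are bounded deterministic Hermitian matrices with limiting eigenvalue distributions and $U_N$ is Haar unitary. Unless one of the two limits is a point mass or both are supported on two points, the eigenvalues near every bulk point converge to the Ginibre process. The intensity is the density of the Brown measure of the free limit. The bulk is an explicit open set which carries all of this Brown measure except finitely many atoms. No regularity of the spectra and no Gaussian component are needed.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The sum of a Hermitian and a skew-Hermitian matrix}
Let $X_N,Y_N$ be deterministic Hermitian $N\times N$ matrices with uniformly bounded norms, whose eigenvalue distributions $\mu_N,\nu_N$ converge weakly to $\mu,\nu$. With $U_N$ Haar distributed on $U(N)$, put
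\begin{equation}\label{eq:model}
M_N=X_N+iU_NY_NU_N^*.
\end{equation}
This is the matrix model of $\sm=x_0+iy_0$, where $x_0,y_0$ are freely independent self-adjoint elements with laws $\mu,\nu$.

Stephanov \cite{St} proposed the case of a Bernoulli law and a semicircle law as a model of QCD. For general $\mu,\nu$, Jarosz and Nowak \cite{JN} derived equations for the limiting eigenvalue density nonrigorously; a regularized form of these equations is established in \cite{BMS,BSS}. Hall and Ho \cite{HH} computed the Brown measure of $\sm$ for semicircular $\nu$. Ho \cite{Ho} then treated the sum of a self-adjoint and an elliptic element, and pointed out that even the global convergence of the eigenvalues was open for a Hermitian matrix plus $i$ times a GUE matrix. Free Poisson $\nu$ is studied in \cite{LNSZ}, and two-point laws in \cite{Zhou}. Global convergence has recently been proved for polynomials in GUE matrices \cite{CKMYZ} and in Wigner matrices \cite{Han}.

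At the scale $N^{-1/2}$ of the eigenvalue spacing, one expects the statistics of the Ginibre ensemble \cite{Gi}, whatever $\mu$ and $\nu$ are. Bulk universality was proved for matrices with i.i.d.\ complex entries by Maltsev and Osman \cite{MO}, and for deformed Ginibre ensembles in \cite{MO,Zhang,ASS}. These proofs rely on independent entries or on a Ginibre component. The model \eqref{eq:model} has neither, and its law is singular with respect to Lebesgue measure. For the Hermitian sum $X_N+U_NY_NU_N^*$, bulk universality was proved by Che and Landon \cite{CL} under additional hypotheses on the spectra.

In this paper we prove bulk universality for \eqref{eq:model}, for all pairs $\mu,\nu$ except the degenerate ones.

\subsection{Statements of results}
\begin{assumption}\label{assump}
Neither $\mu$ nor $\nu$ is a point mass, and at least one of them has three or more points in its support.
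\end{assumption}
This assumption is in force throughout, and it cannot be dropped. If $X_N$ or $Y_N$ is scalar, the eigenvalues lie on a line. If each has two eigenvalues, they lie on a hyperbola \cite{Zhou}.

Let $\mu_1=\mu$ and let $\mu_2$ be the law of $iy_0$. For $z\in\C$ and $\varepsilon\ge0$, consider the following equations in $\C\times\R$ for the unknowns $w_1,w_2\in\C$ and $\eta_1,\eta_2>0$:
\begin{equation}\label{eq:system}
\begin{gathered}
\int\frac{(w_j-\lambda,\ \eta_j)}{|w_j-\lambda|^2+\eta_j^2}\,d\mu_j(\lambda)=\frac{(w,\eta)}{r},\qquad j=1,2,\\
w=w_1+w_2-z,\qquad \eta=\eta_1+\eta_2-\varepsilon,\qquad r=|w|^2+\eta^2.
\end{gathered}
\end{equation}
The {\bf bulk} $\Omega$ is the set of $z$ for which \eqref{eq:system} has a solution with $\varepsilon=0$. The solution is then unique and real analytic in $z$ (Theorem~\ref{thm:bulk}), and we set
\[g(z)=\bar w/r,\qquad \rho(z)=\frac1\pi\frac{\partial g}{\partial\bar z}.\]
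The {\bf Ginibre process} of intensity $\sigma/\pi$ has the correlation functions
\[K_k^\sigma(\zeta_1,\dots,\zeta_k)=\det\Big[\frac\sigma\pi\,e^{\sigma(\zeta_i\bar\zeta_j-|\zeta_i|^2/2-|\zeta_j|^2/2)}\Big]_{i,j=1}^k.\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $z\in\Omega$ and $z_N\to z$, and let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $M_N$. Then $\sigma=\pi\rho(z)$ is positive, and for every $k\ge1$ and $F\in C_c(\C^k)$,
\[\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}F\big(\sqrt N(\lambda_{i_1}-z_N),\dots,\sqrt N(\lambda_{i_k}-z_N)\big)\longrightarrow\int_{\C^k}FK_k^\sigma.\]
In particular, $\sum_i\delta_{\sqrt N(\lambda_i-z_N)}$ converges in distribution to the Ginibre process of intensity $\rho(z)$.
\end{theorem}

The next theorem says that $\Omega$ is the bulk in the usual sense, and that it misses only atoms. Put
\[\mathcal E=\{a+ib\ |\ \mu(\{a\})+\nu(\{b\})\ge1\},\]
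which is a finite set by Assumption~\ref{assump}.

\begin{theorem}\label{thm:bulk}
\begin{enumerate}
\item The set $\Omega$ is open. On $\Omega$, the solution of \eqref{eq:system} with $\varepsilon=0$ is unique and real analytic, and $\Brown(\sm)$ has density $\rho$.
\item A point $z\notin\mathcal E$ lies in $\Omega$ if and only if
\[\limsup_{\varepsilon\to0^+}\ \varepsilon\,\tau[(|\sm-z|^2+\varepsilon^2)^{-1}]>0.\]
\item The set $\Omega\cup\mathcal E$ has full measure for $\Brown(\sm)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item The eigenvalue distribution of $M_N$ converges weakly in probability to $\Brown(\sm)$.
\item Point 1 and the convergence in distribution in Theorem~\ref{thm:main} hold for random $X_N,Y_N$ independent of $U_N$, if $\mu_N\to\mu$ and $\nu_N\to\nu$ in probability and the norms are below a constant with probability tending to one.
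\item Let $H_N$ be bounded deterministic Hermitian matrices with a limiting eigenvalue distribution, and let $G_N,G_N'$ be independent GUE matrices. Let $0<t\le2s$, and if $t=2s$ suppose the limit is not a point mass. Then
\[H_N+\sqrt{s-t/2}\,G_N+i\sqrt{t/2}\,G_N'\]
has Ginibre local statistics at every point of the domain $\Omega_{s,t}$ of \cite{Ho}, with the density found there as intensity.
\end{enumerate}
\end{corollary}

We make no claim about local statistics on the boundary of $\Omega$.

The proof starts from a partial Schur decomposition, as in \cite{FK,MO,Zhang}. It expresses the $k$-point function through the densities of the $k\times k$ corners of the two rotated matrices and an averaged product of $2k$ determinants (Section~\ref{sec:exact}). Each factor has to be controlled far from its saddle point. For the corners we use an entropy inequality of Brascamp--Lieb type (Section~\ref{sec:corner}). For the determinants we use Zirnbauer's color--flavor transformation, in coordinates where the integrand is bounded by its saddle value (Section~\ref{sec:det}). Both bounds come from one normal form of \eqref{eq:system}. We never evaluate the prefactor. We show that its dependence on the model is a $k^2$-th power, and that this leaves only one possible value (Section~\ref{sec:proof}).

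Since $iM_N^*=U_NY_NU_N^*+iX_N$, the roles of $\mu$ and $\nu$ can be exchanged by a reflection. \emph{We assume from now on that the support of $\mu$ has at least three points.}

\section{Background and previous results}
\subsection{The Brown measure and subordination}
The Brown measure \cite{Br} is $\Brown(\sm)=\frac1{4\pi}\Delta_z\,\tau(\log|\sm-z|^2)$, where $\tau$ is the trace. Brown's version of Weyl's inequality states that
\[\int\log\max(\delta,|\lambda-z|)\,d\Brown(\sm)(\lambda)\le\tau[\log\max(\delta,|\sm-z|)],\]
with equality for $\delta=0$. Subtracting the two cases gives
\begin{equation}\label{eq:weyl}
\Brown(\sm)\{|\lambda-z|\le\delta/e\}\le\tau\big[\log^+(\delta/|\sm-z|)\big].
\end{equation}

\begin{theorem}[\cite{BMS,BSS}]\label{thm:subord}
For $\varepsilon>0$, the system \eqref{eq:system} has exactly one solution. It satisfies
\[\eta/r=\varepsilon\,\tau[(|\sm-z|^2+\varepsilon^2)^{-1}],\qquad \bar w/r=\partial_z\,\tau[\log(|\sm-z|^2+\varepsilon^2)].\]
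\end{theorem}
This is \cite[Theorem 2.2]{BMS} for the Hermitizations of $x_0$ and $iy_0$. The subordination functions are the matrices $\left(\begin{smallmatrix}i\eta_j&w_j\\ \bar w_j&i\eta_j\end{smallmatrix}\right)$; they have this form because the iteration which computes them preserves it.

\subsection{Three integration formulas}
We write $c_{N,k}$ for a nonzero real number that depends \emph{only} on $N$ and $k$ and may change from line to line. The Vandermonde determinant is $\Delta$.

If an $N\times N$ matrix has a density $P$ invariant under unitary conjugation, the partial Schur decomposition (see \cite{MO}) gives
\begin{multline}\label{eq:schur}
\E\sum_{\rm distinct}F(\lambda_{i_1},\dots,\lambda_{i_k})\\
=c_{N,k}\int F(\mathbf z)|\Delta(\mathbf z)|^2\prod_{j=1}^k|\det(M'-z_j)|^2\,P\begin{pmatrix}\beta&2C\\0&M'\end{pmatrix}d\beta\,dC\,dM'.
\end{multline}
Here $\beta$ is upper triangular of size $k$, with diagonal $\mathbf z=(z_1,\dots,z_k)$. For $Z=\diag(\zeta_1,\dots,\zeta_k)$, the Harish-Chandra--Itzykson--Zuber formula is
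\begin{equation}\label{eq:hciz}
|\Delta(\zeta)|^2\int_{U(k)}e^{\sigma\Tr ZOZ^*O^*}dO=\Big(\prod_{j<k}j!\Big)\,\sigma^{-k(k-1)/2}\det[e^{\sigma\zeta_i\bar\zeta_j}].
\end{equation}
The third formula is a form of the color--flavor transformation \cite{Zi}.

\begin{lemma}\label{lem:cft}
Let $U\in U(L)$ and $\G\in U(2n)$ be Haar distributed, acting on $\C^{2n}\otimes\C^L$. Let $\G_1,\G_2$ be the first and last $n$ rows of $\G$. If the rows of $A_1,B_1$ are indexed by $\C^{2n}\otimes\C^L$ and the matrices below are square, then
\[\E\left[(\det U)^{-n}\det\begin{pmatrix}A_1&UB_1\\A_0&B_0\end{pmatrix}\right]=d\;\E\left[(\det\G)^{-L}\det\begin{pmatrix}\G_1A_1&0\\0&\G_2B_1\\A_0&B_0\end{pmatrix}\right],\]
where $d>0$ depends only on $n$ and $L$.
\end{lemma}
\begin{proof}
Expanding along the rows $(A_0,B_0)$, we may suppose these rows are absent. Both sides vanish unless $B_1$ has $nL$ columns; for the left side, replace $U$ by $e^{i\theta}U$. Let $\alpha,\beta$ be the wedge products of the columns of $A_1,B_1$. The operator $\E[(\det U)^{-n}U]$ on $\bigwedge^{nL}(\C^{2n}\otimes\C^L)$ projects onto the subspace where $U(L)$ acts by $\det^n$. By skew Howe duality \cite{Howe}, this subspace is an irreducible $U(2n)$-module. Let $d$ be its dimension. It contains the unit vector $e=\bigwedge((0\oplus\C^n)\otimes\C^L)$, so by Schur orthogonality the projection of $\beta$ is $d\,\E[\det(\G_2B_1)\,\G^{-1}e]$. Finally, $\alpha\wedge\G^{-1}e=(\det\G)^{-L}\det(\G_1A_1)$.
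\end{proof}

\section{The bulk of the Brown measure}
This section proves Theorem~\ref{thm:bulk} and sets up the coordinates used afterwards.

\subsection{A normal form of the equations}
Take a solution of \eqref{eq:system} with $\varepsilon=0$ and $z=u+iv$. Define
\[\chi=\frac{\sqrt{r\eta_1\eta_2}}\eta,\qquad\Lambda=\begin{pmatrix}\eta_1/\eta&\chi\bar w/r\\ \chi w/r&\eta_2/\eta\end{pmatrix},\qquad\Lambda'=1-\Lambda,\qquad\mathsf N=\begin{pmatrix}0&0\\1/\chi&0\end{pmatrix}.\]
Then $\Tr\Lambda=1$ and $\det\Lambda=\eta_1\eta_2/r$, so $\Lambda$ and $\Lambda'=(\det\Lambda)\Lambda^{-1}$ are positive definite. Also $\Tr\Lambda\mathsf N=-\Tr\Lambda'\mathsf N=g$. For real $x,y$ put
\begin{gather*}
\sa(x)=\begin{pmatrix}1\\(u-x)/\chi\end{pmatrix},\qquad\sbb(y)=\begin{pmatrix}1\\i(y-v)/\chi\end{pmatrix},\\
q_1=\sa^*\Lambda\sa,\qquad q_2=\sbb^*\Lambda'\sbb,\qquad a=\sa/\sqrt{q_1},\qquad b=\sbb/\sqrt{q_2}.
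\end{gather*}
Brackets denote integration of $x$ against $\mu$, or of $y$ against $\nu$.

\begin{lemma}\label{lem:normal}
\begin{enumerate}
\item We have
\begin{equation}\label{eq:normal}
\av{aa^*}=\av{bb^*}=1_2,\qquad a^*\Lambda a=b^*\Lambda'b=1.
\end{equation}
\item If $\Theta$ is Hermitian and $a^*\Theta a$, $b^*\Theta b$ vanish on the supports of $\mu$, $\nu$, then $\Theta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:system}, the measure $\frac{r\eta_j}\eta(|w_j-\lambda|^2+\eta_j^2)^{-1}d\mu_j$ is a probability measure with mean $w_j-w\eta_j/\eta$. The two means add up to $z$; one is real and the other imaginary. Hence
\begin{equation}\label{eq:wj}
w_1=u+w\eta_1/\eta,\qquad w_2=iv+w\eta_2/\eta.
\end{equation}
Integrating $|w_j-\lambda|^2+\eta_j^2$ shows that each variance is $r\eta_j/\eta-r\eta_j^2/\eta^2=\chi^2$. Expanding the squares with \eqref{eq:wj} identifies the two measures as $d\mu/q_1$ and $d\nu/q_2$. This proves Point 1.

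In Point 2, the quadratic $\sa^*\Theta\sa$ has three zeros, so $\Theta_{11}=\Theta_{22}=\Re\Theta_{12}=0$. Then $\sbb^*\Theta\sbb=-2(\Im\Theta_{12})(y-v)/\chi$ has two zeros, so $\Theta=0$.
\end{proof}

\begin{lemma}\label{lem:stable}
At a solution with $\varepsilon=0$, the Jacobian of \eqref{eq:system} with respect to $(w_1,\eta_1,w_2,\eta_2)$ is invertible.
\end{lemma}
\begin{proof}
Along a curve with parameter $t$ tangent to the kernel, \eqref{eq:wj} and \eqref{eq:normal} hold modulo $t^2$. Put $\Gamma=\diag(1,\chi_t^2/\chi^2)$, $\Theta=\Gamma^{-1/2}\Lambda_t\Gamma^{-1/2}$ and $\Theta'=\Gamma^{-1}-\Theta$. With $a,b$ frozen at $t=0$, equation \eqref{eq:normal} becomes
\[\av{aa^*/a^*\Theta a}=\av{bb^*/b^*\Theta'b}=\Gamma.\]
Let dots denote derivatives at $t=0$, and put $\phi=a^*\dot\Theta a$, $\phi'=b^*\dot\Theta'b$. Then $\av{\phi aa^*}=\av{\phi'bb^*}=-\dot\Gamma=\dot\Theta+\dot\Theta'$, and therefore $\av{\phi^2}+\av{\phi'^2}=\Tr\dot\Gamma^2$. It follows that
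\[\av{|\Lambda^{1/2}(\phi+\dot\Gamma)a|^2}+\av{|\Lambda'^{1/2}(\phi'+\dot\Gamma)b|^2}=\av{\phi^2}+\av{\phi'^2}-\Tr\dot\Gamma^2=0.\]
So $\dot\Gamma$ has three pairwise independent eigenvectors $a(x)$ and is scalar. Since $\dot\Gamma_{11}=0$, we get $\dot\Gamma=0$ and $\phi=\phi'=0$. By Lemma~\ref{lem:normal}, $\dot\Theta=0$. Thus $\dot\chi=0$ and $\dot\Lambda=0$. The unknowns are recovered smoothly from $(\chi,\Lambda)$ through $(w,\eta)/r=(\Lambda_{21},\sqrt{\det\Lambda})/\chi$, $\eta_j=\Lambda_{jj}\eta$ and \eqref{eq:wj}. Hence the kernel is zero.
\end{proof}

\subsection{The domain and the density}
\begin{proof}[{\bf Proof of Theorem~\ref{thm:bulk}}]
By Lemma~\ref{lem:stable}, a solution at $(z,0)$ continues analytically to nearby $(z',\varepsilon)$. For $\varepsilon>0$ the continuation is the solution in Theorem~\ref{thm:subord}. Letting $\varepsilon\to0$ gives uniqueness, and shows that $g=\partial_z\tau(\log|\sm-z|^2)$ on $\Omega$. This proves Point 1.

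Now fix $z\notin\mathcal E$ and let $\varepsilon\to0$, passing to subsequences as needed. Let $R_j(\lambda)$ be the integrand in \eqref{eq:system}. Put $\delta_j=r\int|R_j|^2d\mu_j-1$, which is $r$ times the variance of $R_j$. Then $\eta=(1+\delta_j)\eta_j$, that is,
\begin{equation}\label{eq:delta}
\eta_1=\varepsilon+\delta_2\eta_2,\qquad\eta_2=\varepsilon+\delta_1\eta_1.
\end{equation}
In particular $\delta_1\delta_2<1$. Suppose $r$ is bounded. Then $(w_j,\eta_j)$ is bounded, by \eqref{eq:system}. Since $|R_j(\lambda)-R_j(\lambda')|=|\lambda-\lambda'||R_j(\lambda)||R_j(\lambda')|$ and $\mu_j$ is not a point mass, the variance of $R_j$ is at least a constant times $\int|R_j|^2d\mu_j\ge1/r$. So each $\delta_j$ is bounded below, and hence also above.

We cannot have $r\to0$. Indeed, for every $\delta>0$ the Cauchy--Schwarz inequality gives
\[1\le\big(\mu_j\{|\lambda-w_j|\le\delta\}\,\eta/\eta_j\big)^{1/2}+\sqrt r/\delta.\]
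If $r\to0$, then $w_j$ tends to an atom of $\mu_j$ of mass at least $\lim\eta_j/\eta$, and $z=\lim(w_1+w_2)\in\mathcal E$.

If $\eta/r$ is bounded below, then $r$ is bounded because $\eta\le\sqrt r$. By the above, $\eta$ and $\eta_j=\eta/(1+\delta_j)$ are bounded below, and a limit point solves \eqref{eq:system} with $\varepsilon=0$. With Point 1, this proves Point 2.

For Point 3, let $z\notin\Omega\cup\mathcal E$, so that $\eta/r\to0$. By Theorem~\ref{thm:subord}, the law of $|\sm-z|$ gives mass $o(\delta)$ to $[0,\delta]$. By \eqref{eq:weyl}, the disk of radius $\delta$ about $z$ has Brown measure $o(\delta)$. If $\tau(|\sm-z|^{-2})<\infty$, this improves to $o(\delta^2)$. By the density theorem \cite[Theorem 6.9]{Ma}, the points with the improved bound form a Brown-null set, and so does every subset of $(\Omega\cup\mathcal E)^c$ of $\sigma$-finite length. It remains to show that the points with $\tau(|\sm-z|^{-2})=\infty$ have $\sigma$-finite length. Let $G_j$ be the Cauchy transform of $\mu_j$.

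Suppose $r\to\infty$. Then one of the $(w_j,\eta_j)$ is unbounded, say the first. Expanding \eqref{eq:system} gives $(w,\eta)=(w_1-\tau(x_0),\eta_1)+o(1)$, so $(w_2,\eta_2)\to(z-\tau(x_0),0)$. Hence $z-\tau(x_0)$ is imaginary or is a zero of $G_2$.

Otherwise $\eta_j\to0$ and the $R_j$ are bounded in $L^2$. The limits satisfy
\[G_1(w_1)=G_2(w_2)=1/w\neq0,\qquad z=w_1+w_2-w,\qquad\int|w_j-\lambda|^{-2}d\mu_j<\infty.\]
If $w_1$ is real, then $w$ is real and $w_2\notin i\R$. The function $G_1$ is Lipschitz on each set where $\int|w_1-x|^{-2}d\mu\le L$. If $G_2'(w_2)\neq0$, inverting $G_2$ locally shows that $z$ lies in one of countably many Lipschitz images of subsets of $\R$. If $G_2'(w_2)=0$, then $z$ lies on one of countably many horizontal lines. The case $w_2\in i\R$ is symmetric.

Finally let $w_1\notin\R$ and $w_2\notin i\R$. The limit of $\delta_1\delta_2$ must be $1$, since otherwise \eqref{eq:delta} gives $\eta=O(\varepsilon)$ and $\tau(|\sm-z|^{-2})<\infty$. After discarding countably many points, $w_2$ and $z$ are holomorphic functions of $w_1$ on one of countably many disks. There $\delta_j$ is the squared norm of the holomorphic $L^2(\mu_j)$-valued function $w/(w_j-\lambda)-1$, so $\log\delta_j$ is subharmonic. It is harmonic only if this function spans a fixed line, which is false for $j=1$ because $\mu$ has three support points. So the real analytic function $\log(\delta_1\delta_2)$ is not identically zero, and its zero set has $\sigma$-finite length.
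\end{proof}

\section{The correlation functions}\label{sec:exact}
Write $X=X_N$, $Y=Y_N$, fix $k$, and let $N$ be large. For a Haar distributed $N\times k$ isometry $V$, put
\[m_1=V^*XV,\qquad S_1=V^*X^2V-m_1^2.\]
Let $X'$ be the compression of $X$ to the orthogonal complement of the range of $V$, written in an orthonormal basis that begins with the columns of $(XV-Vm_1)S_1^{-1/2}$. Define $m_2,S_2,Y'$ in the same way from $Y$ and an independent isometry $W$. For simple spectra, $(m_1,S_1)$ and $(m_2,S_2)$ have densities $\pi_X$ and $\pi_Y$; see Section~\ref{sec:gauss}. With $U$ Haar on $U(N-2k)$ and $\hat U=1_k\oplus U$, set
\[\D(\mathbf z)=\E_U\prod_{j=1}^k\big|\det(X'+i\hat UY'\hat U^*-z_j)\big|^2.\]
For a matrix $\beta$ we write $\beta=\Re\beta+i\Im\beta$ with $\Re\beta,\Im\beta$ Hermitian.

\begin{proposition}\label{prop:exact}
For Lebesgue almost every pair of spectra of $X$ and $Y$,
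\[\E\sum_{\rm distinct}F(\lambda_{i_1},\dots,\lambda_{i_k})=c_{N,k}\int F(\mathbf z)|\Delta(\mathbf z)|^2\,\frac{\pi_X(\Re\beta,S)\,\pi_Y(\Im\beta,S)}{(\det S)^{N-2k}}\,\E_{\beta,S}[\D(\mathbf z)]\,d\beta\,dS.\]
The integral is over upper triangular $\beta$ with diagonal $\mathbf z$ and positive $k\times k$ matrices $S$. The expectation is conditional on $m_1=\Re\beta$, $m_2=\Im\beta$ and $S_1=S_2=S$.
\end{proposition}
\begin{proof}
First let the two spectra be independent with smooth densities, and rotate both matrices independently. Then \eqref{eq:schur} applies, with
\[P\begin{pmatrix}\beta&2C\\0&X'+iY'\end{pmatrix}=P_X\begin{pmatrix}\Re\beta&C\\C^*&X'\end{pmatrix}P_Y\begin{pmatrix}\Im\beta&-iC\\iC^*&Y'\end{pmatrix}.\]
By invariance we may take $C=(S^{1/2},0)$ and replace $dC$ by $c_{N,k}(\det S)^{N-2k}dS$. For the same reason, $\int P_X\,dX'=c_{N,k}(\det S)^{2k-N}\pi_X(\Re\beta,S)$, and likewise for $Y$. Given $\beta$ and $S$, the matrices $X',Y'$ are independent and invariant under conjugation by $\hat U$. This proves the formula after averaging over the spectra. Their densities were arbitrary, and countably many $F$ suffice.
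\end{proof}

We may move the spectra into this set of full measure while moving the eigenvalues of $M_N$ by less than $e^{-N}$, for every $U_N$. This does not affect Theorem~\ref{thm:main}, and we assume it has been done.

\medskip\noindent{\bf Conventions.} Fix $z\in\Omega$ and $z_N\to z$. By Lemma~\ref{lem:stable}, the system \eqref{eq:system} for $(\mu_N,\nu_N)$ has a solution near $z$, and the corresponding functions $g_N$ converge to $g$ in $C^1$ there. In Sections~\ref{sec:corner} and \ref{sec:det}, the symbols $u,v,\chi,\Lambda,g,a,b,\dots$ refer to the solution at $z_N$. Brackets refer to $\mu_N,\nu_N$, and $\prod_x,\prod_y$ run over the eigenvalues of $X,Y$. Thus \eqref{eq:normal} holds exactly. We write $z_j=z_N+\zeta_j/\sqrt N$, where $\zeta$ stays in a fixed bounded set, and put
\[\mathcal W=\Big(\chi^{2N}\prod_xq_1(x)\prod_yq_2(y)\Big)^k\exp\Big(2\sqrt N\Re\sum_jg\zeta_j\Big).\]
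The letters $c,C$ are positive constants independent of $N$. A {\bf limit constant} depends only on $(\mu,\nu,z)$, and not on $k$. A sequence of pairs $(V,W)$ is {\bf typical} if for every $p\ge0$,
\[V^*X^pV\to1_k\int x^p\,\frac{d\mu}{q_1},\qquad W^*Y^pW\to1_k\int y^p\,\frac{d\nu}{q_2},\]
with the limiting $q_1,q_2$ on the right.

One observation is used repeatedly. In an orthonormal basis of the Hermitian $k\times k$ matrices, the trace of a homogeneous quadratic polynomial in several such matrices is a sum of $k^2$ copies of one scalar quadratic form. The associated Gaussian integrals are therefore products of $k^2$ integrals of the same kind.

\section{Asymptotic behavior of the corner densities}\label{sec:corner}
Consider the measure
\[d\mathcal B_N=c_{N,k}\,\mathcal W\,\frac{\pi_X(\Re\beta,S)\,\pi_Y(\Im\beta,S)}{(\det S)^{N-2k}}\,d\beta\,dS,\]
extended to the variables $(V,W)$ by their conditional law. This section proves the following.

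\begin{theorem}\label{thm:corner}
For a suitable $c_{N,k}>0$, there are limit constants $\kappa_1,\sigma_1>0$ and $\theta\in\C$ with these properties.
\begin{enumerate}
\item The $\zeta$-marginal of $\mathcal B_N$ converges vaguely to the measure with density
\[\kappa_1^{k^2}\sigma_1^{-k(k-1)/2}\prod_je^{-\sigma_1|\zeta_j|^2-\Re(\theta\zeta_j^2)}.\]
\item For bounded $\zeta$, after removing a set of $\mathcal B_N$-measure $o(1)$, every sequence $(V,W)$ is typical.
\end{enumerate}
\end{theorem}

Let $V_x$ be the rows of $V$ in an eigenbasis of $X$, and similarly $W_y$. The natural variables are the positive matrices
\[\Gamma_X=\sum_x\sa\sa^*\otimes V_x^*V_x,\qquad\Gamma_Y=\sum_y\sbb\sbb^*\otimes W_y^*W_y\]
in $M_2\otimes M_k$. With $\hat m_1=(u-m_1)/\chi$, $\hat m_2=(m_2-v)/\chi$ and $\hat S=S/\chi^2$, they are
\begin{equation}\label{eq:gram}
\Gamma_X=\begin{pmatrix}1&\hat m_1\\ \hat m_1&\hat m_1^2+\hat S\end{pmatrix},\qquad\Gamma_Y=\begin{pmatrix}1&-i\hat m_2\\i\hat m_2&\hat m_2^2+\hat S\end{pmatrix}=\mathsf T\,\Gamma_X\mathsf T^*,
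\end{equation}
where $\mathsf T=1+\mathsf N\otimes(\beta-z_N)$. Both have determinant $\det\hat S$.

\subsection{An entropy inequality}
Regard a positive $\Gamma\in M_2\otimes M_k$ as a $k\times k$ array of $2\times2$ blocks. Factor it as $\mathsf U\diag(\Gamma^{(1)},\dots,\Gamma^{(k)})\mathsf U^*$, with $\mathsf U$ block upper triangular with identity diagonal blocks. Equivalently, $\xi^*\Gamma^{(j)}\xi$ is the minimum of the form $\Gamma$ over the vectors $(0,\dots,0,\xi,*,\dots,*)$ with $\xi$ in place $j$. So $\Gamma^{(j)}$ is increasing and concave in $\Gamma$. The same is then true of
\[f(\Gamma)=\sum_j\Tr\Lambda\log\Gamma^{(j)},\qquad\tilde f(\Gamma)=\sum_j\Tr\Lambda'\log\Gamma^{(j)},\]
and $f+\tilde f=\log\det$. Let $\lambda>0$ be the smaller eigenvalue of $\Lambda$, which is also that of $\Lambda'$.

The next lemma is a stability estimate for a determinantal inequality of Brascamp--Lieb type (compare \cite{Ba}). Its last step is the convexity argument of Kempf and Ness \cite{KN}. We abbreviate $(a\otimes1_k)^*K(a\otimes1_k)$ to $a^*Ka$.

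\begin{lemma}\label{lem:entropy}
Let $\mathsf C(x)$ be positive definite $k\times k$ matrices, and let $\Gamma\ge\av{aa^*\otimes\mathsf C}$.
\begin{enumerate}
\item We have $\av{\log\det\mathsf C}\le f(\Gamma)$. The same holds with $(b,\tilde f)$ in place of $(a,f)$.
\item If the upper left $k\times k$ block of $\Gamma$ is $1_k$, as in \eqref{eq:gram}, and $\ell=\|\log\Gamma\|$, then
\[\av{\log\det\mathsf C}\le f(\Gamma)-c\min(\ell,\ell^2).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Define scalars $\mathsf C^{(j)}(x)$ by the same factorization. The minimum property gives $\Gamma^{(j)}\ge\av{aa^*\mathsf C^{(j)}}$. Since $\av{aa^*}=1$, the operator Jensen inequality yields
\[E_j:=\log\Gamma^{(j)}-\av{aa^*\log\mathsf C^{(j)}}\ge0.\]
Using $a^*\Lambda a=1$, we obtain
\[f(\Gamma)-\av{\log\det\mathsf C}=\sum_j\Tr\Lambda E_j\ge\lambda\sum_j\Tr E_j=\lambda\big(\log\det\Gamma-\av{|a|^2\log\det\mathsf C}\big).\]
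In particular Point 1 holds.

Put $e=a/|a|$ and $K=\Gamma^{-1}$. Multiply the inequality $\log\det(\mathsf C\,e^*Ke)\le\Tr(\mathsf C\,e^*Ke)-k$ by $|a|^2$ and average. The right side becomes $\Tr K\av{aa^*\otimes\mathsf C}-2k\le0$. Hence
\[\sum_j\Tr E_j\ge\mathfrak K(K):=\av{|a|^2\log\det e^*Ke}-\log\det K.\]
The function $\mathfrak K$ is invariant under $K\mapsto(1\otimes h)K(1\otimes h)^*$ for $h\in GL_k$. Minimize the Hilbert--Schmidt norm of the logarithm on this orbit. The minimizer is $\exp H$, where the partial trace of $H$ over $\C^2$ vanishes. The normalization of $\Gamma$ gives $\|\log h^*h\|\le\|H\|$, so $\ell\le2\|H\|$.

By the Cauchy--Binet formula, $t\mapsto\mathfrak K(\exp tH)$ is convex. It vanishes at $0$ together with its first derivative. Its second derivative at $0$ is $\av{|a|^2\|(1-ee^*)He\|_{HS}^2}$. For the limit measure $\mu$, this is zero only if $H$ preserves $e(x)\otimes\C^k$ for three pairwise independent vectors $e(x)$. That forces $H\in1\otimes M_k$, hence $H=0$. So for $\|H\|=1$ and large $N$ the second derivative at $0$ is at least $c$, while the third is bounded on $[0,1]$. Convexity now gives $\mathfrak K(\exp H)\ge c\min(\|H\|,\|H\|^2)$ for all such $H$ of any norm.
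\end{proof}

\subsection{Gaussian representation of the densities}\label{sec:gauss}
Let $\Theta\ge0$ in $M_2\otimes M_k$ satisfy $\sa^*\Theta\sa>0$ on the spectrum of $X$. Give an unconstrained $N\times k$ matrix $V$ the Gaussian density proportional to $\exp(-N\Tr\Theta\Gamma_X)$. Let $p_\Theta$ be the density of $(V^*V,V^*XV,V^*X^2V)$. Its Fourier transform at $\Xi=(\Xi_0,\Xi_1,\Xi_2)$ is
\begin{equation}\label{eq:fourier}
\prod_x\det\Big(1-\frac iN(\sa^*\Theta\sa)^{-1}(\Xi_0+x\Xi_1+x^2\Xi_2)\Big)^{-1},
\end{equation}
which is integrable for simple spectrum and large $N$. Since $\mu$ has three support points, $\|\Xi_0+x\Xi_1+x^2\Xi_2\|\ge c\|\Xi\|$ for at least $cN$ eigenvalues. So \eqref{eq:fourier} is bounded in modulus by $(1+c\|\Xi\|^2/(N\|\Theta\|)^2)^{-cN}$, and
\begin{equation}\label{eq:supdensity}
p_\Theta\le C(\sqrt N\|\Theta\|)^{3k^2}.
\end{equation}
For $Y$ we use the Fourier transform in $\Xi_0$ only. It shows that the density of $W^*W$ is at most $C(\sqrt N\|\Theta\|)^{k^2}$.

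A Haar isometry is a standard Gaussian matrix conditioned on $V^*V=1$. Therefore the normalized density $\hat\pi_X=c_{N,k}\prod_xq_1(x)^k\,\pi_X$ satisfies, for every $\Theta$,
\begin{equation}\label{eq:tilt}
\begin{gathered}
\hat\pi_X(m_1,S)=N^{-k^2/2}e^{N\mathcal L(\Theta)}\,p_\Theta(1,m_1,m_1^2+S),\\
\mathcal L(\Theta)=\Tr\Theta\Gamma_X-k-\av{\log\det a^*\Theta a}.
\end{gathered}
\end{equation}
The analogous formula holds for $\hat\pi_Y$. As $\nu$ may have only two support points, we estimate $\hat\pi_Y$ as a measure.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item With $\ell=\|\log\Gamma_X\|$, we have
\[\hat\pi_X\le CN^{k^2}e^{C\ell}\exp\big(Nf(\Gamma_X)-cN\min(\ell,\ell^2)\big).\]
\item For every $\ell>0$,
\[\int_{\|\log\Gamma_Y\|\le\ell}e^{-N\tilde f(\Gamma_Y)}\,\hat\pi_Y\,dm_2\,dS\le C(1+\sqrt N\ell)^Ce^{C\ell}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta\ge0$ minimize the coercive function $\mathcal L$, and put $\mathsf C=(a^*\Theta a)^{-1}$. Differentiating in positive directions gives $\av{aa^*\otimes\mathsf C}\le\Gamma_X$, and scaling gives $\Tr\Theta\Gamma_X=k$. Thus $\|\Theta\|\le ke^\ell$ and $\mathcal L(\Theta)=\av{\log\det\mathsf C}$. Point 1 follows from Lemma~\ref{lem:entropy}, \eqref{eq:supdensity} and \eqref{eq:tilt}.

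For Point 2, take $\Gamma_0$ with $\|\log\Gamma_0\|\le\ell$, and put $\Theta=\nabla\tilde f(\Gamma_0)$ and $\mathsf C=(b^*\Theta b)^{-1}$. Both $\tilde f-\lambda\log\det$ and $\log\det-\tilde f$ are increasing, so $\lambda\Gamma_0^{-1}\le\Theta\le\Gamma_0^{-1}$. By Lemma~\ref{lem:entropy} and concavity,
\[\av{\log\det\mathsf C}\le\tilde f(\av{bb^*\otimes\mathsf C})\le\tilde f(\Gamma_0)+k-\Tr\Theta\Gamma_0.\]
So the exponent $\mathcal L(\Theta)$ for $Y$ is at most $\tilde f(\Gamma_0)+\Tr\Theta(\Gamma_Y-\Gamma_0)$. The Hessian of $\tilde f$ is $O(e^{C\ell})$ on the convex set $\{\|\log\Gamma\|\le\ell\}$. Hence $\mathcal L(\Theta)\le\tilde f(\Gamma_Y)+C/N$ when $\Gamma_Y$ is in this set and within $N^{-1/2}e^{-C\ell}$ of $\Gamma_0$. By \eqref{eq:tilt} and the bound on the density of $W^*W$, such a ball contributes at most $Ce^{k^2\ell}$. The set is covered by $C(1+\sqrt N\ell)^Ce^{C\ell}$ of these balls.
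\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:corner}}]
An upper triangular $\beta$ is determined by $m_2=\Im\beta$ and the numbers $\Re\zeta_j$. We choose $c_{N,k}$ so that
\[d\mathcal B_N=N^{-k^2}\chi^{4k^2}\,\hat\pi_X\hat\pi_Y\,(\det\hat S)^{2k-N}e^{2\sqrt N\Re\sum g\zeta_j}\,dm_2\,dS\prod_jd\Re\zeta_j.\]

We first prove tightness. Let $\ell=\|\log\Gamma_X\|$. The off-diagonal part of $\beta$ is determined by $m_1$, and $\|\hat m_1\|\le C\min(1,\ell)$. So $\|\mathsf T^{\pm1}-1\|$ and $\|\log\Gamma_Y\|$ are at most $C(\ell+N^{-1/2})$. Since $\mathsf T$ is block upper triangular,
\[\Gamma_Y^{(j)}=e^{E_j}\,\Gamma_X^{(j)}\,e^{E_j^*},\qquad E_j=\mathsf N\zeta_j/\sqrt N.\]
The derivative of $\log\Gamma$ in the direction $E\Gamma+\Gamma E^*$ is $E+E^*+O(\|E\|\,\|\log\Gamma\|)$, as one sees in an eigenbasis of $\Gamma$. Since $\Tr\Lambda'\mathsf N=-g$, it follows that
\[N\big(f(\Gamma_X)-\log\det\hat S\big)+2\sqrt N\Re\sum_jg\zeta_j=-N\tilde f(\Gamma_Y)+O(1+\sqrt N\ell).\]
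By Lemma~\ref{lem:bounds}, the region where $\zeta$ is bounded and $t\le\sqrt N\ell\le t+1$ has $\mathcal B_N$-measure at most
\[C(1+t)^C\exp\big(Ct-c\min(t\sqrt N,t^2)\big).\]
Thus the mass over bounded $\zeta$ is bounded, and it is tight in the variables $\tilde\beta=\sqrt N(\beta-z_N)$ and $\tilde S=\sqrt N(S-\chi^2)$.

Now let $\tilde\beta,\tilde S$ be bounded, and use \eqref{eq:tilt} with $\Theta=\Lambda\otimes1$ for $X$ and $\Theta=\Lambda'\otimes1$ for $Y$. Under these Gaussian measures the entries of $V$ are independent. For polynomials $\phi$, the matrices $\sqrt N(V^*\phi(X)V-\av{\phi/q_1})$ are asymptotically jointly Gaussian, with $k^2$ independent and identically distributed coordinates. The same holds for $W$. Fourier inversion, dominated by the bound following \eqref{eq:fourier}, gives three facts.
\begin{itemize}
\item The function $N^{-3k^2/2}p_\Theta(1,m_1,m_1^2+S)$ for $X$ converges locally uniformly to a product of $k^2$ identical Gaussian functions of the coordinates of $(\Re\tilde\beta,\tilde S)$.
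\item The measure $N^{-k^2/2}p_\Theta(1,m_2,m_2^2+S)\,dm_2\,dS$ for $Y$ converges weakly to a product of $k^2$ identical finite centered Gaussian measures in the coordinates of $(\Im\tilde\beta,\tilde S)$. Here we invert in $\Xi_0$ only. The marginal in $\Im\tilde\beta$ is nondegenerate because $\nu$ is not a point mass.
\item Conditionally on $\beta$ and $S$, the matrices $\sqrt N(V^*X^pV-\av{x^p/q_1})$ are tight, locally uniformly. The corresponding matrices for $W$ are tight conditionally on $W^*W=1$. To see this, add a bounded term $x^p\Xi_p/\sqrt N$ to the Fourier variable $\frac1N(\Xi_0+x\Xi_1+x^2\Xi_2)$ before inverting.
\end{itemize}
The remaining exponent in $d\mathcal B_N$ is
\[N\big(\Tr\Lambda\Gamma_X+\Tr\Lambda'\Gamma_Y-2k-\log\det\hat S\big)+2\sqrt N\Re\sum_jg\zeta_j.\]
By \eqref{eq:gram} its linear terms cancel, and it equals
\[N\Tr\big[\Lambda_{22}\hat m_1^2+\Lambda_{11}\hat m_2^2+\tfrac12(\hat S-1)^2\big]+o(1).\]
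This is bounded, so the third fact and tightness give Point 2.

Integrate the limit over $\tilde S$; the integral converges by the mass bound. We obtain a product of $k^2$ identical functions $\kappa_1e^{-\text{quadratic form}}$ of the coordinates of $(\Re\tilde\beta,\Im\tilde\beta)$. Such a product can be written as
\[\kappa_1^{k^2}\exp\big(-\sigma_1\Tr\tilde\beta^*\tilde\beta-\Re(\theta\Tr\tilde\beta^2)\big)\]
with limit constants $\kappa_1>0$, $\sigma_1\in\R$ and $\theta$. The mass bound for $k=2$ forces $\sigma_1>0$. Integrating the entries of $\tilde\beta$ above the diagonal, and adjusting $c_{N,k}$, gives Point 1.
\end{proof}

\section{Asymptotic behavior of the determinants}\label{sec:det}
We turn to the second factor in Proposition~\ref{prop:exact}. Let $Z=\diag(\zeta_1,\dots,\zeta_k)$.

\begin{theorem}\label{thm:det}
For a suitable $c_{N,k}$, the ratio $c_{N,k}\D/\mathcal W$ is bounded uniformly in $V,W$ and bounded $\zeta$. There are limit constants $\kappa_2\neq0$, $\sigma_2,\theta_1,\theta_2$ such that along every typical sequence, locally uniformly in $\zeta$,
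\[c_{N,k}\frac{\D}{\mathcal W}\longrightarrow\kappa_2^{k^2}\prod_je^{\theta_1\zeta_j^2+\theta_2\bar\zeta_j^2}\int_{U(k)}e^{\sigma_2\Tr ZOZ^*O^*}dO.\]
\end{theorem}

\subsection{An integral over a Grassmannian}
We start from
\[\det\begin{pmatrix}1&\hat U\\z_j-X'&i\hat UY'\end{pmatrix}=\det U\,\det(X'+i\hat UY'\hat U^*-z_j).\]
Subtract $iv$ times the first block row from the second, and divide the second by $\chi$. The block columns become $(1+\mathsf N\zeta_j/\sqrt N)\sa(X')$ and $\hat U\sbb(Y')$. The conjugate determinant is given by the same formula with the scalar coefficients conjugated. For $k\times k$ matrices $Z_1,Z_2$, define
\begin{gather*}
\mathsf D=N^{-1/2}\big[(\mathsf N\otimes Z_1)\oplus(\mathsf N\otimes Z_2)\big],\\
A(x)=(1+\mathsf D)\big[(\sa(x)\oplus\bar\sa(x))\otimes1_k\big],\qquad B(y)=(\sbb(y)\oplus\bar\sbb(y))\otimes1_k.
\end{gather*}
The last two are $4k\times2k$ matrices, affine in $x$ and $y$. Let $P$ and $P^\perp$ select the first $k$ and the last $N-2k$ coordinates of $\C^{N-k}$. Lemma~\ref{lem:cft} with $n=2k$ and $L=N-2k$ gives
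\begin{equation}\label{eq:dual}
c_{N,k}\,\D/\mathcal W=\chi^{-2k^2}e^{-2\sqrt N\Re\sum g\zeta_j}\int_{U(4k)}I(\G;Z,Z^*)\,d\G,
\end{equation}
where
\[I(\G;Z_1,Z_2)=\frac{(\det\G)^{2k-N}}{\prod_xq_1(x)^k\prod_yq_2(y)^k}\det\begin{pmatrix}\G_1P^\perp A(X')&0\\0&\G_2P^\perp B(Y')\\PA(X')&PB(Y')\end{pmatrix}.\]
This depends on $\G$ only through the projection $\Pi=\G_1^*\G_1$. For $O\in U(k)$ put $\mathsf O=1_{2k}\oplus(1_2\otimes O)$. Row and column operations show that
\begin{equation}\label{eq:cov}
I(\G\mathsf O;Z_1,Z_2)=I(\G;Z_1,OZ_2O^*).
\end{equation}

Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that $J\bar HJ^*=\Tr H-H$ for Hermitian $H\in M_2$. The matrix
\[\G^0=\begin{pmatrix}\Lambda^{1/2}&J\bar\Lambda^{1/2}\\ \Lambda'^{1/2}&-J\bar\Lambda'^{1/2}\end{pmatrix}\otimes1_k\]
is unitary with determinant $1$. Let $\mathcal M\cong U(k)$ be the manifold of the projections belonging to the matrices $\G^0\mathsf O$. Let $d(\Pi)$ be the distance from $\Pi$ to $\mathcal M$.

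\begin{lemma}\label{lem:saddle}
For $\mathsf D=0$,
\[\big\langle\|\G_1AA^*\G_1^*/q_1-1\|_{HS}^2\big\rangle+\big\langle\|\G_2BB^*\G_2^*/q_2-1\|_{HS}^2\big\rangle\ge c\,d(\Pi)^2,\]
and the left side vanishes on $\mathcal M$.
\end{lemma}
\begin{proof}
We suppress factors $\otimes1_k$. Put $\mathsf R=\Lambda^{1/2}\oplus\bar\Lambda^{1/2}J^*$, and let $\hat\Pi$ project onto $\mathsf R^{-1}\operatorname{ran}\Pi$. Then
\[\mathsf R^*(AA^*/q_1-1)\mathsf R=\gamma\oplus(-\gamma),\qquad\gamma(x)=\Lambda^{1/2}aa^*\Lambda^{1/2}-\Lambda,\]
and $\gamma$ is traceless. Moreover $\ker\Pi=(\mathsf R^*)^{-1}\ker\hat\Pi$, and $(\mathsf R^*)^{-1}$ is a multiple of the matrix $\mathsf R$ formed with $\Lambda'$. So the two terms are comparable to the mean square compressions of $\gamma\oplus(-\gamma)$ to $\operatorname{ran}\hat\Pi$ and of $\gamma'\oplus(-\gamma')$ to $\ker\hat\Pi$, where $\gamma'(y)=\Lambda'^{1/2}bb^*\Lambda'^{1/2}-\Lambda'$.

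For the limit measures, the matrices $\gamma(x),\gamma'(y)$ span the traceless Hermitian matrices. Indeed, let a traceless $H$ be orthogonal to all of them, and put $t=\Tr H\Lambda$. A computation in an eigenbasis of $\Lambda$ gives
\[\Lambda^{1/2}(H-t)\Lambda^{1/2}=\Lambda'^{1/2}(H+t)\Lambda'^{1/2}.\]
This Hermitian form vanishes on every $a(x)$ and $b(y)$, so $H=0$ by Lemma~\ref{lem:normal}.

For traceless Hermitian $\gamma$, the matrix $\gamma\oplus(-\gamma)$ is a multiple of a unitary. Its compressions to the two half-dimensional spaces therefore have the same Hilbert--Schmidt norm. This is a constant times the norm of its anticommutator with $\Sigma=2\hat\Pi-1$. Hence the left side in the lemma is comparable to the squared distance from $\Sigma$ to the linear space of Hermitian matrices that anticommute with all $\gamma\oplus(-\gamma)$. That space is
\[\left\{\begin{pmatrix}0&1_2\otimes O\\1_2\otimes O^*&0\end{pmatrix}\ \middle|\ O\in M_k\right\}.\]
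Since $\Sigma^2=1$, requiring $O$ to be unitary changes the distance by at most a constant factor. The unitary $O$ correspond exactly to $\mathcal M$.
\end{proof}

\begin{lemma}\label{lem:dominate}
Uniformly in $V,W,\G$ and bounded $\zeta$,
\[|I(\G;Z,Z^*)|\le C\exp\Big(2\sqrt N\Re\sum_jg\zeta_j-cN\,d(\Pi)^2\Big).\]
\end{lemma}
\begin{proof}
Multiply the two block columns in the definition of $I$ on the right by $q_1(X')^{-1/2}$ and $q_2(Y')^{-1/2}$, and call the result $T$. By eigenvalue interlacing, $|I|\le C|\det T|$. Since $\|T\|\le C$,
\[2\log|\det T|\le\Tr(TT^*-1)-c\Tr(TT^*-1)^2.\]
Up to the order of its rows, $T$ is a bounded perturbation of bounded rank of
\[(\G_1A/\sqrt{q_1})(X')\oplus(\G_2B/\sqrt{q_2})(Y').\]
Replacing $T$ by this matrix, and then $X',Y'$ by $X,Y$, changes the two traces by $O(1)$. By \eqref{eq:normal}, the first trace is thus $2N\Re\Tr\Pi\mathsf D+O(1)$. By Lemma~\ref{lem:saddle}, the second is at least $cNd(\Pi)^2-C$. On $\mathcal M$ the diagonal blocks of $\Pi$ are $\Lambda\otimes1$ and $\bar\Lambda\otimes1$. Hence
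\[N\Tr\Pi\mathsf D=2\sqrt N\Re\sum_jg\zeta_j+O(\sqrt N\,d(\Pi)),\]
and the error is absorbed by the quadratic term.
\end{proof}

\subsection{The contribution of the saddle manifold}
The next lemma removes the dependence on $V$ and $W$. Its essential point is that the constant is not zero.

\begin{lemma}\label{lem:ratio}
There is a limit constant $\kappa_3\neq0$ such that, if $(V,W)$ is typical, $\G-\G^0\to0$ and $Z_1,Z_2$ are bounded, then
\[I(\G;Z_1,Z_2)=\pm\big(\kappa_3^{k^2}+o(1)\big)(\det\G)^{-N}\prod_x\det\frac{\G_1A(x)}{\sqrt{q_1(x)}}\prod_y\det\frac{\G_2B(y)}{\sqrt{q_2(y)}}.\]
The sign depends only on $N$ and $k$.
\end{lemma}
\begin{proof}
Write $A(x)=A(0)+x\dot A$ and $B(y)=B(0)+y\dot B$. At $\G=\G^0$, $\mathsf D=0$, the matrices $\G_1\dot A$ and $\G_2\dot B$ are invertible. Nearby we can therefore write $\G_1A(x)=\G_1\dot A\,(x-Q_1)$ and $\G_2B(y)=\G_2\dot B\,(y-Q_2)$. Put $\mathbf i=\diag(i,-i)$. A direct computation using \eqref{eq:wj} shows that $Q_j\to Q_j^0\otimes1_k$, where
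\[Q_1^0=\begin{pmatrix}w_1&-\eta_1\\ \eta_1&\bar w_1\end{pmatrix},\qquad\mathbf i\,Q_2^0=\begin{pmatrix}w_2&-\eta_2\\ \eta_2&\bar w_2\end{pmatrix}.\]
Each $Q_j^0$ is a quaternion with nonreal eigenvalues $\omega_j,\bar\omega_j$.

Let $X''$ be the compression of $X'$ to its last $N-2k$ coordinates. In $M_{2k}\otimes M_k$ put
\[\mathbf G=V^*(Q_1-X)^{-1}V,\qquad\mathbf G'=P(Q_1-X')^{-1}P^*,\qquad\Sigma_1=Q_1-\mathbf G'^{-1}.\]
Schur's formula gives
\[\mathbf G^{-1}=Q_1-m_1-S_1^{1/2}\mathbf G'S_1^{1/2},\qquad\det(Q_1-X'')=\det(Q_1-X)\det\mathbf G\det\mathbf G'.\]
Define $\Sigma_2$ and $Y''$ in the same way. Eliminating the $P^\perp$ blocks, the determinant in $I$ equals, up to sign,
\[\det\big(\G_1A(X'')\big)\,\det\big(\G_2B(Y'')\big)\,\det\big(A(0)+\dot A\Sigma_1,\ B(0)+\dot B\Sigma_2\big).\]

Let $G$ be the Cauchy transform of the probability measure $d\mu/q_1$. Then $1/G(\omega)=\omega-u-\chi^2\tilde G(\omega)$, where $\tilde G$ is the Cauchy transform of another probability measure. That measure is a point mass exactly when the first one has two support points. So $s_1(\omega)=\omega-1/\tilde G(\omega)$ has strictly negative imaginary part in the upper half plane. The analogous function $s_2$ for $\nu$ has nonpositive imaginary part there. By typicality, $\mathbf G,\mathbf G',\Sigma_1$ converge to $G(Q_1^0),\tilde G(Q_1^0),s_1(Q_1^0)$, each tensored with $1_k\otimes1_k$; likewise for $Y$.

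Consequently each correction factor converges to the $k^2$-th power of a limit constant. This includes the factors $\det(\G_1\dot A)^{-2k}$ and $\det(\G_2\dot B)^{-2k}$. These constants are clearly nonzero, except for the one from the last determinant above. That one is a nonzero multiple of
\[\det\big(s_1(Q_1^0)-u+\mathbf i\,(s_2(Q_2^0)-v)\big).\]
We have $s_j(Q_j^0)=\alpha_j-t_jQ_j^0$ with $\alpha_j$ real and $t_j=-\Im s_j(\omega_j)/\Im\omega_j$. Thus $t_1>0$ and $t_2\ge0$. The matrix in question is a quaternion whose lower left entry is $-t_1\eta_1-t_2\eta_2\neq0$, so it is invertible.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:det}}]
The manifold $\mathcal M$ has codimension $7k^2$ in the Grassmannian. After multiplying \eqref{eq:dual} by $N^{7k^2/2}$, the uniform bound follows from Lemma~\ref{lem:dominate}.

Parametrize a tubular neighborhood of $\mathcal M$ by
\[\G=\G(\xi)\,\mathsf O,\qquad\G(\xi)=\exp\begin{pmatrix}0&\xi\\-\xi^*&0\end{pmatrix}\G^0.\]
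The tangent vector to $\mathcal M$ generated by a Hermitian $H$ corresponds to $\xi=-i\sqrt{\det\Lambda}\,1_2\otimes H$. So we let $\xi$ range over the orthogonal complement, which is the real tensor product of a fixed seven-dimensional subspace of $M_2$ with the Hermitian $k\times k$ matrices. At $\xi=0$, the invariant measure is $c_{N,k}(\det\Lambda)^{k^2/2}\,dO\,d\xi$.

By \eqref{eq:cov}, the integrand is $I(\G(\xi);Z_1,Z_2)$ with $Z_1=Z$ and $Z_2=OZ^*O^*$. Put $\xi=\tilde\xi/\sqrt N$, apply Lemma~\ref{lem:ratio}, and expand the logarithm of the product there.

At $\xi=0$, $\mathsf D=0$, the matrices $\G_1A/\sqrt{q_1}$ and $\G_2B/\sqrt{q_2}$ are unitary, with determinants $(-1)^k$ and $1$. By this and \eqref{eq:normal}, the term linear in $\xi$ is $N\Tr\dot\G\G^{0*}=0$. The term linear in $\mathsf D$ is $N\Tr\Pi\mathsf D=2\sqrt N\Re\sum g\zeta_j$, which cancels the exponential in \eqref{eq:dual}. At the base point all matrices have the form $(\cdot)\otimes1_k$. So the second order term converges to $\Tr\mathcal Q(\tilde\xi,Z_1,Z_2)$, where $\mathcal Q$ is a homogeneous quadratic polynomial in nine variables whose coefficients are limit constants. The remainder is $o(1)$.

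Lemma~\ref{lem:dominate} shows that $\Re\mathcal Q(\cdot,0,0)$ is negative definite, and it justifies dominated convergence. The Gaussian integral over $\tilde\xi$ is a product of $k^2$ seven-dimensional integrals. Together with the previous factors it gives
\[\kappa_2^{k^2}\exp\Tr\big(\theta_1Z_1^2+\theta_2Z_2^2+\sigma_2Z_1Z_2\big),\qquad\kappa_2\neq0.\]
It remains to integrate over $O$.
\end{proof}

\section{The Ginibre limit}\label{sec:proof}
\subsection{The local statistics}
The following lemma will determine the prefactor.

\begin{lemma}\label{lem:rigid}
Let $\sigma,\vartheta>0$. Suppose that for every $k$, the $k$-point correlation measures of a sequence of point processes converge vaguely to $\vartheta^{k^2}K_k^\sigma$. Then $\vartheta=1$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ count the points in the disk $\sigma|\zeta|^2\le n$. The limit of its variance is at most $\vartheta n+(\vartheta^4-\vartheta^2)n^2$. If $\vartheta<1$, this is negative for large $n$.

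Suppose $\vartheta>1$. The Ginibre kernel on this disk has eigenvalues $p_j=\mathbb P(\mathrm{Poisson}(n)\ge j)$, $j\ge1$; see \cite{HKPV}. Hence $\E\binom{\mathcal N}k\to\vartheta^{k^2}e_k$, where $e_k$ is the $k$-th elementary symmetric function of the $p_j$. Fix an integer $L\ge4e\vartheta^4$, and take $n=2k$ and $l=Ln$.

For $j\le k$ we have $p_j\ge1/2$, so $e_k\ge2^{-k}$. From $p_j\le(en/j)^j$ we get $\sum_{j>l/2}p_j\le(2e/L)^{l/2}$. Any $l$ distinct indices include at least $l/2$ that exceed $l/2$. So $e_l\le2^l(2e/L)^{l^2/4}$, and $\vartheta^{l^2}e_l\le1$. Every nonnegative integer $\mathcal N$ satisfies $\binom{\mathcal N}k\le\binom{\mathcal N}l+2^{k+l}$. Therefore
\[\vartheta^{k^2}2^{-k}\le1+2^{(2L+1)k},\]
which is false for large $k$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Let $R_{N,k}$ be the $k$-point correlation measure of the points $\sqrt N(\lambda_i-z_N)$. By Proposition~\ref{prop:exact} and Theorems~\ref{thm:corner} and \ref{thm:det},
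\[c_{N,k}R_{N,k}\longrightarrow(\kappa_1\kappa_2)^{k^2}\sigma_1^{-k(k-1)/2}|\Delta(\zeta)|^2\prod_je^{-\sigma_1|\zeta_j|^2+h(\zeta_j)}\int_{U(k)}e^{\sigma_2\Tr ZOZ^*O^*}dO\]
vaguely, where $h(\zeta)=\theta_1\zeta^2+\theta_2\bar\zeta^2-\Re(\theta\zeta^2)$. Replacing $z_N$ by $z_N+\zeta_0/\sqrt N$ changes neither $c_{N,k}$ nor the limit constants. So the limit for $k=1$ is translation invariant. This forces $h=0$ and $\sigma_2=\sigma_1=:\sigma>0$. Applying \eqref{eq:hciz} and taking absolute values, we find numbers $c_{N,k}>0$ with
\begin{equation}\label{eq:almost}
c_{N,k}R_{N,k}\longrightarrow\vartheta^{k^2}K_k^\sigma,\qquad\vartheta=|\kappa_1\kappa_2|/\sigma.
\end{equation}

Next we identify $\sigma$. Take $k=1$ and a typical sequence, and put $q(\zeta)=\Re(\theta\zeta^2)+\sigma|\zeta|^2$. Theorem~\ref{thm:det} gives
\[\log\D(z_N+\zeta/\sqrt N)-\log\D(z_N)=2\sqrt N\Re\big(g_N(z_N)\zeta\big)+q(\zeta)+o(1).\]
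Compare this with the same formula at the base point $z_N+\zeta_0/\sqrt N$. Since $g_N\to g$ in $C^1$,
\[q(\zeta+\zeta_0)-q(\zeta)-q(\zeta_0)=2\Re\big[(\zeta_0\,\partial_zg+\bar\zeta_0\,\partial_{\bar z}g)\,\zeta\big].\]
The coefficient of $\bar\zeta_0\zeta$ gives $\sigma=\partial_{\bar z}g=\pi\rho(z)$.

The numbers $c_{N,k}$ in \eqref{eq:almost} do not depend on the model, so one example determines them. Let $X_N,Y_N$ be independent GUE matrices of variance $1/2$, so that $M_N$ is a Ginibre matrix. For the limiting semicircle laws, $w_j=0$, $\eta_j=1/2$ solves \eqref{eq:system} at $z=0$, and $\sigma=1$ by the circular law. Outside an event of probability $o(N^{-k})$, the spectra are bounded and within $o(1)$ of the semicircle law. Since \eqref{eq:almost} holds along every such sequence of spectra, it holds after averaging over them, with some constant $\vartheta_0$. But in this example $R_{N,k}\to K_k^1$ by \cite{Gi}. Hence $c_{N,k}\to\vartheta_0^{k^2}$.

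For the general model we conclude that $R_{N,k}\to(\vartheta/\vartheta_0)^{k^2}K_k^\sigma$. Lemma~\ref{lem:rigid} gives $\vartheta=\vartheta_0$. Convergence in distribution follows because the Ginibre process is determined by its correlation functions \cite{HKPV}.
\end{proof}

\subsection{The global law and the elliptic model}
\begin{proof}[{\bf Proof of Corollary~\ref{cor:main}}]
Take $\varphi\in C_c(\C)$ nonnegative with integral $1$, and put
\[n_R(z)=R^{-2}\sum_i\varphi\big(\sqrt N(\lambda_i-z)/R\big).\]
Theorem~\ref{thm:main} with $k=1,2$ gives $\limsup_N\E|n_R(z)-\rho(z)|^2\le C/R^2$, uniformly on compact subsets of $\Omega$. Integrate against a test function and let $R\to\infty$. This shows that the eigenvalue distribution converges vaguely on $\Omega$, in probability, to $\Brown(\sm)$.

Pass to a subsequence along which this convergence and that of the $*$-moments are almost sure, and let $\pi_\infty$ be a weak limit point of the eigenvalue distributions. We have $|M_N-z|^2\le|M_N-z|^2+\varepsilon^2$, and logarithmic potentials converge in $L^1_{\rm loc}$. So $\int\log|z-\lambda|\,d\pi_\infty(\lambda)\le\tau(\log|\sm-z|)$ for almost every $z$. Averaging over small disks shows that $\pi_\infty$ gives each point at least its Brown mass. By Theorem~\ref{thm:bulk}, $\pi_\infty\ge\Brown(\sm)$, and two probability measures so ordered are equal. This proves Point 1. Point 2 follows by conditioning on $X_N,Y_N$ and passing to subsequences.

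For Point 3, put $t'=t/2$ and apply Point 2 to $X_N=H_N+\sqrt{s-t'}\,G_N$ and $Y_N=\sqrt{t'}\,G_N'$. The law $\nu$ is semicircular and $\mu$ is not a point mass, so it suffices to show $\Omega_{s,t}\subset\Omega$. By \cite{HH,Ho}, the points of $\Omega_{s,t}$ are
\[z=\alpha-t'\int\frac{(\alpha-x)\,d\mu(x)}{(\alpha-x)^2+\gamma^2}+2i\gamma_0,\qquad\text{where}\quad\int\frac{d\mu(x)}{(\alpha-x)^2+\gamma^2}=\frac1{t'},\]
with $\alpha,\gamma_0\in\R$ and $|\gamma_0|<\gamma$. Put $w_1=\alpha+i\gamma_0$ and $\eta_1=(\gamma^2-\gamma_0^2)^{1/2}$. Define $(w,\eta)$ by the equation for $j=1$ in \eqref{eq:system}, and put $w_2=z+w-w_1$ and $\eta_2=\eta-\eta_1$. Then $\eta_2=\delta_1\eta_1>0$, as in \eqref{eq:delta}, and
\[w_2=w-t'\bar w/r,\qquad\eta_2=\eta-t'\eta/r.\]
These two relations are the matrix Dyson equation for the Hermitization of $iy_0$ at $(w_2,\eta_2)$. By uniqueness of its solution \cite{HRS}, the equation for $j=2$ holds as well. Hence $z\in\Omega$.
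\end{proof}

\end{document}
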